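\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\def\nd{\noindent}
\def\R{\mathbb R}
\def\eop{\hfill $\square$ \medskip}

\numberwithin{equation}{section}

\begin{document}

\title{\bf Global Attraction to the Kink for the Defocusing Generalized KdV Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We consider the non-integrable equations $u_t+u_{xxx}-(u^p)_x=0$, $p=5,7,9,\dots$, with $u\to\pm1$ as $x\to\pm\infty$. We prove that the kink is asymptotically stable under perturbations of arbitrary size. If the data have finite energy and mild decay as $x\to+\infty$, then the solution converges to a fixed translate of the kink in $H^1(x>-(1+\sigma)t)$ for some $\sigma>0$. With no decay assumption, every finite energy solution converges locally to the kink along a set of times of density one.
\end{abstract}

\section{Introduction}

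Equations of KdV type with a non-convex flux describe long internal waves in a stratified fluid. Besides solitary waves they carry smooth fronts, or kinks, which join two different constant states \cite{HM}, \cite{EHS}. The basic examples are the defocusing generalized KdV equations
\begin{equation}\label{gkdv}
u_t+u_{xxx}-(u^p)_x=0,\qquad u(0,x)=u_0(x),\qquad x\in\R,
\end{equation}
where $u$ is real and $p$ is an odd integer. The kink is the solution $K(x+t)$ determined by
\[
K''=K^p-K,\qquad K(0)=0,\qquad K(\pm\infty)=\pm1 .
\]
For $p=3$ this is the integrable modified KdV equation. Throughout the paper, $p\geq5$.

The Cauchy problem for \eqref{gkdv} with decaying data was studied by Kato \cite{Ka} and by Kenig, Ponce and Vega \cite{KPV}. Palacios \cite{Pa} proved local well-posedness on a bounded background, which includes data in $K+H^1(\R)$.

There is a large literature on small perturbations of traveling waves. Orbital stability of kinks is treated by Zhidkov \cite{Zh}. Asymptotic stability of solitons for focusing equations goes back to Pego and Weinstein \cite{PW} and to Martel and Merle \cite{MM}. For $p=3$, asymptotic stability of the kink was proved by Merle and Vega \cite{MV} and by Buckmaster and Koch \cite{BK}, and Mu\~noz \cite{Mu} studied multi-kinks. These last three works rely on the Miura or Gardner transformation, which has no counterpart for $p\geq5$.

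Results for large solutions of the non-integrable equations mostly concern situations in which no traveling wave can appear. Tao \cite{Ta} found a monotonicity formula for defocusing equations on the zero background. It led to the scattering theorems of Dodson \cite{Do} and of Farah, Linares, Pastor and Visciglia \cite{FLPV}. Very recently, scattering for the focusing quintic equation below the soliton mass, together with a description of the dynamics at or near that mass, was obtained in \cite{A1}, \cite{A2}.

Here we ask whether a solution which joins $-1$ to $1$ must develop a kink, however far from $K$ it starts. Linear waves on the states $\pm1$ have velocities at most $-p$, and the dark solitons on these states have velocities in $(-p,-1)$. The kink, with velocity $-1$, should therefore come out in front. The difficulty is that a large solution might contain other coherent structures, such as a wobbling kink or a bound state of several kinks and antikinks. Perturbation theory cannot exclude them. We show that they do not exist and that the kink does emerge.

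\medskip
\nd{\bf Global Attraction Theorem.} {\it Let $p\geq5$ be odd. Suppose that $u_0\in K+H^1(\R)$ and
\begin{equation}\label{decay}
\int_0^\infty\|u_0-1\|_{L^2(x,\infty)}\,dx<\infty .
\end{equation}
Then there exist $a\in\R$ and $\sigma>0$ such that the solution of \eqref{gkdv} satisfies}
\[
\lim_{t\to+\infty}\|u(t)-K(\,\cdot+t-a)\|_{H^1(x>-(1+\sigma)t)}=0 .
\]

\nd{\bf Remarks.}
\begin{enumerate}
\item[(1)] There is no restriction on the size or the energy of the data. Condition \eqref{decay} holds if $x_+^s(u_0-1)\in L^2$ for some $s>1$. To our knowledge this is the first theorem of this kind for a traveling wave of a non-integrable generalized KdV equation.

\item[(2)] Theorem 7.1 also treats data which do not satisfy \eqref{decay}. On an open dense subset of $K+H^1(\R)$ the same conclusion holds with $a$ replaced by a function $a(t)=o(t)$. For every $u_0\in K+H^1(\R)$ we prove local convergence to the kink along a set of times of density one. For data outside the open dense set we do not prove convergence along all times.

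\item[(3)] As a consequence, every solution in $K+H^1(\R)$ whose orbit is precompact up to translations is a kink (Corollary 7.3).

\item[(4)] By conservation of energy, convergence in $H^1(\R)$ is impossible unless $u_0$ is a kink. The theorem says that all the excess energy falls behind the kink at a linear rate.
\end{enumerate}

We work in the frame of the kink and set $w(t,x)=1-u(t,x-t)$. Then
\begin{equation}\label{eq}
w_t+w_{xxx}-(W'(w))_x=0,\qquad
W(s)=\frac{(s-1)^{p+1}-1}{p+1}-\frac{(s-1)^2-1}{2}.
\end{equation}
The polynomial $W$ is nonnegative and vanishes only at $0$ and $2$. It satisfies $W(2-s)=W(s)$ and $W''(0)=p-1\geq4$. With $g=\sqrt{2W}$, the kink becomes the stationary solution $k=1-K$, where
\[
k'=-g(k),\qquad k(0)=1,\qquad k(-x)=2-k(x).
\]

The proof rests on a weighted energy identity. Kato's identity \cite{Ka} for $\int\psi w^2$, with $\psi$ increasing, has a good sign only where $w$ is small. We let the weight depend on the solution. Let
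\[
m(t,x)=\int_x^\infty w(t,y)^2\,dy,
\]
and let $r(t,x)$ be the value taken by the kink at the point which has the same mass $m(t,x)$ to its right. We will show that
\begin{equation}\label{idea}
r_t+J_x=-D\leq0
\end{equation}
for an explicit flux $J$, and that $D$ measures the distance from $w$ to the translates of $k$. Integrating \eqref{idea} shows that every solution comes close to the kink. The same identity, applied to the part of the solution behind the kink, shows that this part moves away and does not return.

The cumulative mass was used as a coordinate by Benguria and Loss \cite{BL} to prove a sharp interpolation inequality. Virial weights which depend on the cumulative mass and energy are the main tool of \cite{A1}, \cite{A2}. The identity \eqref{idea} is of a different form and involves only the mass. We also use Bogomol'nyi's decomposition of the energy \cite{Bo} and almost monotonicity arguments of the type introduced by Martel and Merle \cite{MM}.

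The paper is organized as follows. Section 2 contains the derivation of \eqref{idea}. In section 3 we discuss global existence and decay on the right. In section 4 we obtain bounds, uniform in time, for data satisfying \eqref{decay}. Section 5 gives two criteria for closeness to the kink. In section 6 we show that closeness to the kink on a half-line persists. The main theorem is proved in section 7.

\medskip
\nd{\bf The weight function.} Define $q:[0,\infty)\to[0,2)$ by
\[
\int_0^{q(m)}\frac{s^2}{g(s)}\,ds=m,\qquad\text{so that}\qquad q'=\frac{g(q)}{q^2}.
\]
The substitution $s=k(y)$ shows that $k(x)=q\big(\int_x^\infty k^2\big)$. We write $m_*=\int_0^\infty k^2$, so that $q(m_*)=1$.

\medskip
\nd{\bf Lemma 1.1.} {\it We have $sW'(s)<2W(s)$ for $0<s<2$. The function $q$ is increasing and concave, it is comparable to $\min(1,\sqrt m)$, and $2-q(m)\leq Ce^{-cm}$.}

\medskip
\nd{\it Proof.} The function $sW'-2W$ and its derivative vanish at $0$. Its second derivative is $sW'''$, which is negative on $(0,1)$. This proves the first claim on $(0,1]$. On $[1,2)$ we have $W'\leq0<W$. It follows that $g(s)/s^2$ is decreasing on $(0,2)$, so $q$ is concave. The bounds on $q$ hold because $g$ vanishes to first order at $0$ and at $2$. \eop

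\section{Main Identity}

We introduce the polynomials
\[
F(s)=2sW'(s)-2W(s),\qquad P(s)=\frac{F(s)}{s^2},
\]
and for $s\in\R$ and $r>0$ we set
\[
\Theta(s,r)=P(s)-P(r)-\frac{P'(r)}{4r^3}\,(s^4-r^4).
\]
The next lemma expresses the fact that $P$ is a convex function of $s^4$ for $s>0$. This is where $p\geq5$ is essential.

\medskip
\nd{\bf Lemma 2.1.} {\it If $r>0$ and $s\neq r$, then $\Theta(s,r)>0$.}

\medskip
\nd{\it Proof.} We have
\begin{equation}\label{Pprime}
P'(s)=\frac{2(s^2W''-2sW'+2W)}{s^3}=\frac2{s^3}\int_0^s\tau^2W'''(\tau)\,d\tau ,
\end{equation}
where $W'''(\tau)=p(p-1)(\tau-1)^{p-2}$ is strictly increasing. For $s>0$ let $S(s)=P'(s)/s^3$. Then
\[
S'(s)=\frac2{s^7}\Big(s^3W'''(s)-6\int_0^s\tau^2W'''(\tau)\,d\tau\Big).
\]
If $s\leq1$, then $W'''(s)\leq0$, and so
\[
6\int_0^s\tau^2W'''(\tau)\,d\tau<2s^3W'''(s)\leq s^3W'''(s).
\]
If $s>1$, then $\tau-1<(\tau/s)(s-1)$ for $0<\tau<s$. Hence $W'''(\tau)<(\tau/s)^{p-2}W'''(s)$ and
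\[
6\int_0^s\tau^2W'''(\tau)\,d\tau<\frac6{p+1}\,s^3W'''(s)\leq s^3W'''(s).
\]
Thus $S$ is strictly increasing. Since $\Theta(r,r)=0$ and $\partial_s\Theta=s^3(S(s)-S(r))$, the lemma holds for $s\geq0$.

By \eqref{Pprime}, for $s>0$,
\[
P'(s)+P'(-s)=2p(p-1)\int_0^1\tau^2\big[(\tau s-1)^{p-2}-(\tau s+1)^{p-2}\big]\,d\tau<0 .
\]
Therefore $P(-s)>P(s)$, and $\Theta(-s,r)>\Theta(s,r)\geq0$. \eop

For $0<r\leq2$ let
\[
b(r)=-\frac{rW'(r)+2W(r)}{2r^5},\qquad d(r)=\frac{W'(r)}2-\frac{3W(r)}r .
\]
The function $d$ is a polynomial. Using Lemma 1.1 for the last statement, we have
\begin{equation}\label{dprop}
b(2)=d(2)=d(0)=0,\qquad d'(0)=-(p-1),\qquad d<0\ \text{ on }(0,2).
\end{equation}
Since $q'$ is singular at $0$, we shift the mass by a parameter $\delta\geq0$. Given a function $w$, with $m=\int_x^\infty w^2$, we define
\begin{align*}
r&=q(m+\delta),\qquad h=q'(m+\delta)=\frac{g(r)}{r^2},\\
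J_\delta&=b(r)\,w^4+d(r)-2h\,ww_x,\\
D_\delta&=3h\Big(w_x+\frac{g(r)}{r^3}\,w^3\Big)^2+h\,w^2\,\Theta(w,r).
\end{align*}
We set $D_0=0$ where $m=0$. By Lemma 2.1, $D_\delta\geq0$.

\medskip
\nd{\bf Lemma 2.2} (Main Identity). {\it Let $\delta>0$. Let $w$ be a smooth solution of
\[
w_t+w_{xxx}-(W'(w))_x=f,
\]
where $w$ and $f$ are continuous in time with values in $H^\infty(y,\infty)$ for every $y\in\R$. Then}
\begin{equation}\label{main}
\partial_tr+\partial_xJ_\delta+D_\delta=2h\int_x^\infty wf\,dy .
\end{equation}

\nd{\it Proof.} Since $F'(s)=2sW''(s)$, multiplication of the equation by $2w$ gives
\begin{equation}\label{localmass}
(w^2)_t=\big(-(w^2)_{xx}+3w_x^2+F(w)\big)_x+2wf .
\end{equation}
Integrating from $x$ to $\infty$ and multiplying by $h$, we obtain
\[
r_t=h\,(w^2)_{xx}-3h\,w_x^2-h\,w^2P(w)+2h\int_x^\infty wf\,dy .
\]
We have $r_x=-hw^2$ and $h_x=-h_1w^2$, where
\[
h_1=q''(m+\delta)=\frac{W'(r)}{r^4}-\frac{4W(r)}{r^5}.
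\]
Hence
\[
\partial_xJ_\delta=(4b(r)+2h_1)\,w^3w_x-h\,w^2\big(b'(r)w^4+d'(r)\big)-h\,(w^2)_{xx}.
\]
Adding these equalities,
\begin{equation}\label{sum}
\begin{split}
r_t+\partial_xJ_\delta-2h\int_x^\infty wf\,dy
={}&-3h\,w_x^2+(4b+2h_1)\,w^3w_x\\
&-h\,w^2\big(P(w)+b'w^4+d'\big).
\end{split}
\end{equation}
We now compute the three coefficients, using $g^2=2W$ and \eqref{Pprime}. With all functions evaluated at $r$,
\begin{align*}
4b+2h_1&=-\frac{12W}{r^5}=-6h\,\frac{g}{r^3},\\
b'&=-\frac{W''}{2r^4}+\frac{W'}{r^5}+\frac{5W}{r^6}=\frac{3g^2}{r^6}-\frac{P'}{4r^3},\\
d'&=\frac{W''}2-\frac{3W'}r+\frac{3W}{r^2}=\frac{rP'}4-P .
\end{align*}
With these values the right side of \eqref{sum} equals $-D_\delta$. \eop

\section{Global existence and decay on the right}

The energy density, the energy and the energy of the kink are
\[
e=\tfrac12w_x^2+W(w),\qquad E(w)=\int e\,dx,\qquad E_*=E(k)=\int_0^2g(s)\,ds .
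\]
For $w\in H^1(y,\infty)$ we have Bogomol'nyi's identity
\begin{equation}\label{bog}
\int_y^\infty e\,dx=\int_0^{w(y)}g(s)\,ds+\frac12\int_y^\infty(w_x+g(w))^2\,dx .
\end{equation}
Since $g(w)|w_x|\leq e$, the variation of $\int_0^wg$ over an interval is at most the energy in that interval. So for $w\in k+H^1(\R)$,
\begin{equation}\label{basic}
\|w\|_{L^\infty}\leq C,\qquad W'(w)^2+F(w)^2+(w-2)_+^2\leq CW(w),
\end{equation}
where $C$ depends only on $p$ and on an upper bound for $E(w)$.

We use the following special case of the theorem of Palacios \cite{Pa}. For $s>1/2$, equation \eqref{eq} is locally well posed in $k+H^s(\R)$. The solution is unique in $k+C([0,T];H^s)$, it depends continuously on the data $w_0$, and $T$ depends only on $\|w_0-k\|_{H^s}$. We call a solution {\it smooth} if $w-k$ is continuous in time with values in every $H^s$.

Let $w$ be a smooth solution. Let $\Psi(t,x)$ be smooth, with $\Psi$ and its derivatives bounded and decaying exponentially as $x\to-\infty$. Then
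\begin{align}
\frac d{dt}\int\Psi w^2&=\int(\Psi_t+\Psi_{xxx})\,w^2-\int\Psi_x\big(3w_x^2+F(w)\big),\label{katom}\\
\frac d{dt}\int\Psi e&=\int(\Psi_t+\Psi_{xxx})\,e-\int\Psi_x\Big(\frac32w_{xx}^2+2W''(w)w_x^2+\frac12W'(w)^2\Big).\label{katoe}
\end{align}
The first identity follows from \eqref{localmass}. The second follows by integration by parts from
\[
e_t=\big(\tfrac12V^2-w_xV_x\big)_x,\qquad V=w_{xx}-W'(w),
\]
which also gives conservation of energy.

\medskip
\nd{\bf Lemma 3.1} (Existence). {\it For $w_0\in k+H^1(\R)$ the solution of \eqref{eq} is global and conserves $E$. On bounded time intervals it depends continuously on $w_0$, and it is a uniform limit in $k+H^1(\R)$ of smooth solutions.}

\medskip
\nd{\it Proof.} For a smooth solution, conservation of energy and \eqref{basic} give
\[
\frac d{dt}\|w-k\|_{L^2}^2=-2\int(w-k)_x\,(W'(w)-W'(k))\leq C .
\]
Thus $\|w-k\|_{H^1}$ is bounded on bounded intervals. As in \cite{Ka},
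\[
\frac d{dt}\int\Big(w_{xx}^2+\frac53W''(w)w_x^2\Big)
=\int\Big(\frac53(W''W''')(w)\,w_x^3-\frac1{12}W^{(5)}(w)\,w_x^5\Big).
\]
The right side is at most $C(1+\|w_{xx}\|_{L^2}^{3/2})$, which gives an $H^2$ bound. The usual energy estimate then bounds the higher norms. Hence data in $k+H^\infty$ give global smooth solutions. The remaining statements follow from the $H^1$ bound and the local theory in $H^1$. \eop

Fix an even function $\chi\in C_0^\infty(-2,2)$ which equals $1$ on $[-1,1]$ and is nonincreasing on $[0,\infty)$. Let $\chi_n(x)=\chi(x/n)$. By Lemma 2.2 and approximation, every solution in $k+H^1(\R)$ satisfies, for $\delta>0$,
\begin{equation}\label{integrated}
\int\chi_n\,(r(t)-r(0))\,dx+\int_0^t\!\!\int\chi_nD_\delta\,dx\,ds=\int_0^t\!\!\int\chi_n'\,J_\delta\,dx\,ds .
\end{equation}
The identity \eqref{katom} extends to these solutions in the same way.

Since $W''(0)\geq4$, we can fix $\eta\in(0,1/4)$ such that
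\[
W(s)\geq s^2,\quad F(s)\geq2s^2,\quad W''(s)\geq2,\quad W'(s)^2\geq4W(s)\qquad\text{for }|s|\leq2\eta .
\]
In particular, by the symmetry of $W$,
\begin{equation}\label{goodflux}
2W''(w)w_x^2+\tfrac12W'(w)^2\geq2e\qquad\text{where }|w|\leq2\eta\ \text{ or }\ |w-2|\leq2\eta .
\end{equation}
We also fix $\psi(x)=(1+\exp(-x))^{-1}$. It satisfies $|\psi'''|\leq\psi'\leq\psi$ and $\psi'\leq\exp(-|x|)$.

\medskip
\nd{\bf Lemma 3.2.} {\it Let $w$ be a solution in $k+H^1(\R)$. Suppose that a function $X:[0,\infty)\to\R$ satisfies
\[
X(s)\leq X(t)+C_1+\tfrac14(t-s)\quad(0\leq s\leq t),\qquad |w(t,x)|\leq\eta\quad(x\geq X(t)).
\]
Then for $\rho=w^2$ and for $\rho=e$, and for all $t,y\geq0$,}
\[
\int_{X(t)+y}^\infty\rho(t,x)\,dx\leq C\int\psi\big(x-y-\tfrac t4\big)\,\rho(0,x)\,dx+C\exp(-y).
\]

\nd{\it Proof.} Fix $t$ and $y$. By approximation we may suppose that $w$ is smooth on $[0,t]$, with $2\eta$ in place of $\eta$. We use \eqref{katom} or \eqref{katoe} with
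\[
\Psi(s,x)=\psi\big(x-X(t)-y-\tfrac12(t-s)\big).
\]
Then $\Psi_s+\Psi_{xxx}\leq\frac32\Psi_x$, so the total integrand is nonpositive for $x\geq X(s)$. By \eqref{basic}, the region $x<X(s)$ contributes at most $C\exp(-y-\frac14(t-s))$. We integrate over $0\leq s\leq t$. It remains to note that $\Psi(t,x)\geq\frac12$ for $x\geq X(t)+y$, and that $\Psi(0,x)\leq C\psi(x-y-\frac t4)$ because $X(t)\geq X(0)-C_1-\frac t4$. \eop

\section{An a priori estimate}

In terms of $w$, condition \eqref{decay} reads
\begin{equation}\label{H}
\int_0^\infty m(0,x)^{1/2}\,dx<\infty .
\end{equation}
We will often use the elementary inequality $w^2\geq2-(w-2)^2$. It gives
\begin{equation}\label{mleft}
m(t,x)\geq2(y-x)-\int_{-\infty}^y(w(t)-2)^2\qquad\text{for }x<y .
\end{equation}
In particular $2-q(m)$ is integrable near $-\infty$, by Lemma 1.1. Define
\[
A(t)=\int_0^\infty q(m)\,dx-\int_{-\infty}^0(2-q(m))\,dx .
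\]

\nd{\bf Theorem 4.1.} {\it Let $w_0\in k+H^1(\R)$ satisfy \eqref{H}. Then $A$ is bounded and nonincreasing on $[0,\infty)$, and}
\begin{equation}\label{apriori}
\sup_{t\geq0}\Big(\int_0^\infty q(m)\,dx+\int_{-\infty}^0(w-2)^2\,dx\Big)+\int_0^\infty\!\!\int D_0\,dx\,dt<\infty .
\end{equation}

\nd{\it Proof.} {\bf Monotonicity.} Fix $\delta>0$ and let $n\to\infty$ in \eqref{integrated}. The term $hww_x$ contributes $O(n^{-1/2})$ to $\int\chi_n'J_\delta$. The function $b(r)w^4+d(r)$ is bounded. It tends to $d(q(\delta))$ as $x\to+\infty$ and, by \eqref{dprop}, to $0$ as $x\to-\infty$. Hence the right side of \eqref{integrated} tends to $-t\,d(q(\delta))$. Set
\[
A_\delta(t)=\int_0^\infty(r-q(\delta))\,dx-\int_{-\infty}^0(2-r)\,dx .
\]
By concavity $0\leq r-q(\delta)\leq q(m)$, so $A_\delta(0)$ is finite. Monotone convergence gives
\[
A_\delta(t)+\int_0^t\!\!\int D_\delta=A_\delta(0)-t\,d(q(\delta)).
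\]
As $\delta\downarrow0$, the functions $r-q(\delta)$ and $2-r$ increase to $q(m)$ and $2-q(m)$, and $d(q(\delta))\to0$. By monotone convergence and Fatou's lemma,
\begin{equation}\label{Amon}
A(t)+\int_0^t\!\!\int D_0\leq A(0).
\end{equation}
In particular \eqref{H} holds at every later time. We can therefore start from any time, and $A$ is nonincreasing.

\medskip
\nd{\bf A conserved quantity.} Choose $X=X(t)$ with $m(t,X)=m_*$. Where $m>0$ we have $4|w|\leq q(m)+4w^2/q(m)$, and where $m=0$ we have $w=0$. Since $w^2dx=-dm$,
\begin{equation}\label{L1}
4\int_X^\infty|w|\leq\int_X^\infty q(m)\,dx+4\int_0^{m_*}\frac{dm}{q(m)}\leq\int_X^\infty q(m)\,dx+C .
\end{equation}
Hence
\[
Y(t)=\int_0^\infty(w^2-4w)\,dx+\int_{-\infty}^0(w-2)^2\,dx
\]
is finite. The function $z=2-w$ also solves \eqref{eq}, and $F(z)^2\leq CW(z)=CW(w)$. So \eqref{localmass} for $z$ gives $\frac d{dt}\int\chi_nz^2=O(n^{-1/2})$. Letting $n\to\infty$, we find that $Y(t)=Y(0)$.

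\medskip
\nd{\bf Lower bound.} Moving the point of splitting from $0$ to $X$,
\begin{align}
A&=2X+\int_X^\infty q(m)-\int_{-\infty}^X(2-q(m)),\label{AX}\\
Y&=-4X+\int_X^\infty(w^2-4w)+\int_{-\infty}^X(w-2)^2 .\nonumber
\end{align}
For $x<X$ we have $2-q(m)\leq1$. If also $|w|\leq\frac14$, then $2-q(m)\leq\frac13(w-2)^2$. If instead $|w|>\frac14$, then $2-q(m)\leq16(2-q(m))w^2$. Therefore
\begin{equation}\label{left}
\int_{-\infty}^X(2-q(m))\,dx\leq\frac13\int_{-\infty}^X(w-2)^2\,dx+16\int_0^\infty(2-q(m))\,dm .
\end{equation}
The terms in $X$ cancel in $2A+Y$. By \eqref{L1} and \eqref{left},
\[
2A+Y\geq\int_X^\infty q(m)\,dx+\frac13\int_{-\infty}^X(w-2)^2\,dx-C .
\]
The left side is nonincreasing and $Y$ is constant. So $A$ is bounded, and both integrals on the right are bounded uniformly in $t$. By \eqref{AX} and \eqref{left}, $X(t)$ is bounded as well. Together with \eqref{Amon} this proves \eqref{apriori}. \eop

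\section{Coercivity}

We first show that a function for which $D_\delta$ is small is close to a kink.

\medskip
\nd{\bf Lemma 5.1.} {\it Let $w_n\in k+H^1(\R)$ have bounded energy, and let $m_n=\int_x^\infty w_n^2$. Let $\delta_n\geq0$ tend to $0$. Let $I_n=(\alpha_n,\beta_n)$ be intervals, possibly equal to $\R$, with $m_n(\alpha_n)\to\infty$ and $m_n(\beta_n)\to0$. Suppose that
\[
\int_{I_n}D_{\delta_n}[w_n]\,dx\to0 .
\]
Then there are $a_n\in\R$ such that $w_n(\cdot+a_n)-k\to0$ in $H^1(-R,R)$ and in $L^2(-R,\infty)$ for every $R>0$.}

\medskip
\nd{\it Proof.} Let $r_n=q(m_n+\delta_n)$ and $0<\varepsilon<m_*/2$. For large $n$ the set $\{|m_n-m_*|<\varepsilon\}$ lies in $I_n$. It has measure $2\varepsilon$ with respect to $w_n^2\,dx$, and $h$ is bounded below on it. So the infimum of $\Theta(w_n,r_n)$ over this set tends to $0$. A diagonal argument gives points $a_n$ at which $m_n\to m_*$ and $\Theta(w_n,r_n)\to0$. By Lemma 2.1 and \eqref{basic}, $w_n(a_n)\to1$. After a translation, $a_n=0$.

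It suffices to prove the convergence along a subsequence of any given subsequence. We may thus assume that $w_n\to\bar w$ locally uniformly. Then $m_n\to\bar m=m_*-\int_0^x\bar w^2$ locally uniformly. The set $I=\{\bar m>0\}$ is an open interval containing $(-\infty,0]$. Each compact subset of $I$ lies in $I_n$ for large $n$, and on it $r_n$ converges uniformly to $\bar r=q(\bar m)\in(0,2)$. Hence $\bar w^2\,\Theta(\bar w,\bar r)=0$ on $I$.

By Lemma 2.1 the continuous function $\bar w/\bar r$ takes only the values $0$ and $1$ on $I$. Since $\bar w(0)=1$, we have $\bar w=\bar r$ on $I$. Then
\[
\bar r'=-q'(\bar m)\,\bar w^2=-g(\bar r),\qquad\bar r(0)=1,
\]
so $\bar w=\bar r=k$ on $I$. As $k$ never vanishes, $I=\R$ and $\bar m=\int_x^\infty k^2$. The first term of $D_{\delta_n}$ now shows that $w_n'\to-g(k)=k'$ in $L^2_{loc}$. Finally $m_n(-R)\to\int_{-R}^\infty k^2$, which turns the local convergence into convergence in $L^2(-R,\infty)$. \eop

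The second criterion is the stability of \eqref{bog} on a half-line.

\medskip
\nd{\bf Lemma 5.2.} {\it For every $\omega>0$ there is $\theta>0$ with the following property. If $w\in H^1(y,\infty)$, $|w(y)-2|\leq\theta$ and $\int_y^\infty e\leq E_*+\theta$, then
\[
\|w-k(\cdot-X)\|_{H^1(y,\infty)}\leq\omega
\]
for some $X\geq y+2$.}

\medskip
\nd{\it Proof.} Let $w_n$ and $y_n$ satisfy the hypotheses with $\theta_n\to0$. After a translation, $w_n(0)=1$ and $y_n<0$. The $w_n$ are uniformly bounded, and by \eqref{bog} we have $w_n'+g(w_n)\to0$ in $L^2(y_n,\infty)$. Since $g$ is locally Lipschitz, Gronwall's inequality gives $w_n-k\to0$ in $H^1((y_n,\infty)\cap(-R,R))$ for every $R$. Since $k<2$, it follows that $y_n\to-\infty$.

The energy of $w_n$ outside $(-R,R)$ therefore tends to that of $k$, which is small for large $R$. This energy bounds the variation of $\int_0^{w_n}g$. So for large $R$ and $n$ we have $|w_n-2|\leq\eta$ on $(y_n,-R)$ and $|w_n|\leq\eta$ on $(R,\infty)$. On these two intervals the energy controls the squared $H^1$ norm of $w_n-2$ and of $w_n$, respectively. Hence $\|w_n-k\|_{H^1(y_n,\infty)}\to0$. \eop

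\section{Persistence Theorem}

We now show that a solution which is close to the kink on a long enough half-line stays close to it on a half-line which expands linearly in time. The rest of the solution may be large.

\medskip
\nd{\bf Theorem 6.1.} {\it For every $M>0$ there is $\sigma>0$ with the following property. For every $\omega>0$ there is $L\geq2$ such that, if $w_0\in k+H^1(\R)$ and
\begin{equation}\label{hyp}
E(w_0)<M,\qquad\int_{-\infty}^0(w_0-2)^2<M,\qquad\|w_0-k\|_{H^1(-4L,\infty)}<\frac1L,
\end{equation}
then, with $\ell(t)=L+\sigma t$, there is a function $X$ satisfying
\begin{align}
&\|w(t)-k(\cdot-X(t))\|_{H^1(-2\ell(t),\infty)}\leq\omega,\label{p1}\\
&|X(0)|\leq\omega,\qquad|X(t)-X(s)|\leq\omega(1+t-s),\label{p2}\\
&\int_{-\infty}^{-2\ell(t)}(w(t)-2)^2\,dx\leq M+1\label{p3}
\end{align}
for all $0\leq s\leq t$.}

\medskip
\nd{\it Proof.} In this proof the constants $c,C>0$ depend only on $p$ and $M$.

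\medskip
\nd{\bf Choice of $\sigma$.} By \eqref{dprop} there is $r_1\in(0,q(M+2))$ such that $d'\leq-1$ on $[0,r_1]$, and there is $c_1>0$ such that $d\leq-c_1$ on $[r_1,q(M+2)]$. Fix $\delta\in(0,1]$ with $q(\delta)\leq r_1$ and $|d(q(\delta))|\leq c_1/2$. Set $\sigma=\frac15\min(1,c_1/4)$. Then
\begin{equation}\label{speed}
d(r)-d(q(\delta))\leq-5\sigma\,(r-q(\delta))\qquad\text{for }q(\delta)\leq r\leq q(M+2).
\end{equation}

We may assume that $\omega\leq\sigma/2$. We may also assume that $w$ is smooth. Indeed, the conditions \eqref{hyp} are open, and the conclusions pass to the limit by Lemma 3.1 if we take for $X$ a pointwise cluster point of the approximating functions.

Let $z=2-w$. We consider an interval $[0,T]$ on which
\begin{equation}\label{boot}
|z(t,x)|\leq\eta\qquad\text{for }-3\ell(t)\leq x\leq-\ell(t).
\end{equation}
For large $L$ this holds at $t=0$ with $\eta/2$ in place of $\eta$. We will show that, for $L$ large independently of $T$, the bounds \eqref{p1}--\eqref{p3} hold on $[0,T]$ and \eqref{boot} holds there with $\eta/2$. The theorem then follows by continuity.

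\medskip
\nd{\bf The energy on the right.} Take $\Psi=\psi(x+2\ell(t))$ in \eqref{katoe}. Then $\Psi_t+\Psi_{xxx}\leq\frac32\Psi_x$. In the region \eqref{boot} we use \eqref{goodflux}. Outside it we use $\Psi_x\leq\exp(-\ell)$ and \eqref{basic}. With $\Omega(t)=[-2\ell(t),-2\ell(t)+1]$, this gives
\[
\frac d{dt}\int\Psi e+c\,\|z\|_{H^2(\Omega(t))}^2\leq C\exp(-\ell(t)).
\]
By \eqref{hyp}, $\int\Psi e\leq E_*+C/L$ at $t=0$. Hence
\begin{equation}\label{en}
\int\Psi e\,(t)+c\int_0^t\|z\|_{H^2(\Omega(s))}^2\,ds\leq E_*+\frac CL .
\end{equation}
For each $t$ there is $y\in[-\frac32\ell,-\ell]$ with $z(t,y)^2\leq W(w(t,y))\leq2M/L$. By \eqref{bog}, $\int_y^\infty e\geq E_*-C/L$. We have $\Psi\geq1-\exp(-L/2)$ on $(y,\infty)$ and $\Psi\geq\frac12$ on $(-2\ell,y)$. So \eqref{en} implies
\begin{equation}\label{flux}
\int_{-2\ell}^ye+\int_0^t\|z\|_{H^2(\Omega(s))}^2\,ds\leq\frac CL,\qquad\int_{-2\ell}^\infty e\leq E_*+\frac CL .
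\end{equation}
On $(-2\ell,y)$ we have $z^2+z_x^2\leq2e$, and therefore $z(t,-2\ell)^2\leq C/L$.

\medskip
\nd{\bf The position of the kink.} Let $\omega_1\leq\min(\omega,\eta/4)$ be a small positive number. For large $L$, Lemma 5.2 gives $X(t)\geq-2\ell(t)+2$ such that \eqref{p1} holds with $\omega_1$ in place of $\omega$. Fix a nonzero function $\varphi\geq0$ in $C_0^\infty(-1,1)$. The function $\Phi(a)=\int\varphi(x)k(x-a)\,dx$ is strictly increasing. Since the translates of $k$ are stationary solutions, equation \eqref{eq} and the bound just obtained give
\[
\Big|\frac d{dt}\int\varphi(x-X(s))\,w(t,x)\,dx\Big|\leq C\omega_1\qquad\text{for }t\geq s .
\]
Thus $|\Phi(X(t)-X(s))-\Phi(0)|\leq C\omega_1$ for $s\leq t\leq s+1$. By \eqref{hyp} we also have $|\Phi(X(0))-\Phi(0)|\leq C(\omega_1+1/L)$. If $\omega_1$ is small and $L$ is large, \eqref{p2} follows. In particular $|X(t)|\leq\ell(t)/2$. So for large $L$,
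\[
|z|\leq\omega_1+2-k(-L/2)\leq\eta/2\qquad\text{on }[-2\ell,-\ell].
\]

\nd{\bf The part behind the kink.} Let $\zeta$ be smooth, with $0\leq\zeta\leq1$, $\zeta=1$ on $(-\infty,0]$ and $\zeta=0$ on $[1,\infty)$. Set $v=\zeta(x+2\ell(t))\,z$. Since $z$ solves \eqref{eq},
\[
v_t+v_{xxx}-(W'(v))_x=f,
\]
where $f(t)$ is supported in $\Omega(t)$ and $\|f\|_{L^2}\leq C\|z\|_{H^2(\Omega)}$. By \eqref{flux}, the quantity $N(t)=\int|vf|\,dx$ satisfies
\begin{equation}\label{N}
\int_0^TN(t)\,dt\leq\frac CL .
\end{equation}
As $\frac d{dt}\int v^2=2\int vf$, we get $\int v^2\leq M+1$ for large $L$. This proves \eqref{p3}.

We apply Lemma 2.2 to $v$, with the number $\delta$ fixed above. For the rest of the proof, $r$, $h$, $J_\delta$ and $D_\delta$ are formed from $v$ and $\mu=\int_x^\infty v^2$. Since $\delta\leq\mu+\delta\leq M+2$, we have $c\leq h\leq C$ and $r\geq c$. The function $H=r-q(\delta)$ is comparable to $\mu$. Also $v_x^2\leq C(D_\delta+v^2)$, because $v$ is bounded. Together with \eqref{speed} this gives
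\begin{equation}\label{Jbound}
J_\delta-d(q(\delta))\leq-5\sigma H+C(D_\delta+v^2).
\end{equation}
Both $H$ and $J_\delta-d(q(\delta))$ vanish for $x\geq-2\ell+1$.

For $0<\kappa\leq1$ set
\[
\Xi=\psi\big(\kappa(x+4\ell(t))\big),\qquad B(t)=\int\Xi H\,dx .
\]
Then $\Xi_t=4\sigma\Xi_x$ and $0\leq\Xi_x\leq\kappa\Xi$. By \eqref{main} and \eqref{Jbound},
\begin{align*}
B'&=4\sigma\int\Xi_xH+\int\Xi_x\big(J_\delta-d(q(\delta))\big)-\int\Xi D_\delta+2\int\Xi h\Big(\int_x^\infty vf\,dy\Big)dx\\
&\leq-\sigma\int\Xi_xH-\int\Xi D_\delta+C\kappa\int\Xi\,(D_\delta+v^2)+C(\kappa^{-1}+\ell)N .
\end{align*}
An integration by parts shows that $\int\Xi_xH=\int\Xi hv^2\geq c\int\Xi v^2$. We fix $\kappa$, depending only on $p$ and $M$, so small that the third term is absorbed by the first two. Then $B'\leq C\ell N$.

By \eqref{hyp} and the exponential convergence of $k$ to $2$, we have $\mu(0,-4L)\leq C/L^2$. It follows that $B(0)\leq C$. By \eqref{N}, $B(t)\leq C\ell(t)/L$. On the other hand, on $[-4\ell,-3\ell]$ we have $\Xi\geq\frac12$ and $H\geq c\,\mu(t,-3\ell)$. Therefore
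\[
\int_{-3\ell}^{-2\ell}z^2\,dx\leq\mu(t,-3\ell)\leq\frac{CB(t)}{\ell(t)}\leq\frac CL .
\]
Since $\|z_x\|_{L^2}^2\leq2M$, we conclude that $|z|\leq CL^{-1/4}\leq\eta/2$ on $[-3\ell,-2\ell]$ for large $L$. This completes the improvement of \eqref{boot}. \eop

\section{Main Theorem}

We can now state the full result. Part (b) is the theorem of the introduction, since $u(t,x)=1-w(t,x+t)$.

\medskip
\nd{\bf Theorem 7.1} (Main Theorem). {\it Let $p\geq5$ be odd, and let $w$ be the solution of \eqref{eq} with data $w_0\in k+H^1(\R)$.
\begin{enumerate}
\item[(a)] There are a set $\mathcal T\subset[0,\infty)$ of density one and a function $a(t)$ such that, for every $R>0$,
\[
w(t,\cdot+a(t))-k\to0\quad\text{in }H^1(-R,R)\text{ and in }L^2(-R,\infty)
\]
as $t\to\infty$ in $\mathcal T$.

\item[(b)] If $w_0$ satisfies \eqref{H}, then there are $a\in\R$ and $\sigma>0$ such that
\[
\lim_{t\to\infty}\|w(t)-k(\cdot-a)\|_{H^1(-\sigma t,\infty)}=0 .
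\]

\item[(c)] There is an open dense set $\mathcal O\subset k+H^1(\R)$, containing all data which satisfy \eqref{H}, such that for $w_0\in\mathcal O$ there are $\sigma>0$ and $X(t)=o(t)$ with
\begin{equation}\label{conv}
\lim_{t\to\infty}\|w(t)-k(\cdot-X(t))\|_{H^1(-\sigma t,\infty)}=0 .
\end{equation}
\end{enumerate}}

Parts (b) and (c) use the following consequence of section 6.

\medskip
\nd{\bf Lemma 7.2.} {\it Suppose that there are $t_n\geq0$ and $a_n\in\R$ such that $w(t_n,\cdot+a_n)-k\to0$ in $H^1(-R,\infty)$ for every $R$, and
\[
\sup_n\int_{-\infty}^{a_n}(w(t_n)-2)^2\,dx<\infty .
\]
Then \eqref{conv} holds for some $\sigma>0$ and some $X(t)=o(t)$.}

\medskip
\nd{\it Proof.} Let $M$ exceed this supremum and $E(w_0)$, and take $\sigma$ from Theorem 6.1. For each $\omega>0$ the function $w(t_n,\cdot+a_n)$ satisfies \eqref{hyp} for some $n$. The half-line $x>a_n-2L-2\sigma(t-t_n)$ contains $(-\sigma t,\infty)$ for large $t$. So there is a function $X_\omega$ such that, for all large $t$,
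\[
\|w(t)-k(\cdot-X_\omega(t))\|_{H^1(-\sigma t,\infty)}\leq\omega,\qquad|X_\omega(t)|\leq2\omega t .
\]
We take $X=X_{1/j}$ on $[T_j,T_{j+1})$, where $T_j\to\infty$ sufficiently fast. \eop

\nd{\it Proof of Theorem 7.1.} {\bf Part (a).} Choose $C_0\geq0$ such that $F(w)\geq-C_0w^2$ for all $t$ and $x$. Let $T$ be large and set $n=(C_0+2)T$. We first locate the mass for $0\leq t\leq T$.

Let $\vartheta$ be smooth and nondecreasing, with $\vartheta=0$ on $(-\infty,1]$ and $\vartheta=1$ on $[2,\infty)$. For $\Psi=\vartheta((x-C_0t)/T)$, the right side of \eqref{katom} is at most $\int\Psi_{xxx}w^2\leq CT^{-2}$. Hence
\begin{equation}\label{mr}
\sup_{0\leq t\leq T}m(t,n)\leq m(0,T)+\frac CT\to0\qquad\text{as }T\to\infty .
\end{equation}
Next, by \eqref{eq} and \eqref{basic},
\[
\frac d{dt}\int\chi_nw=-\int\chi_n'\,W'(w)-\int\chi_n''\,w_x=O(n^{-1/2}).
\]
Since $w_0-k\in L^2$, this gives
\[
\int\chi_nw(t)\geq2\int_{-\infty}^0\chi_n-C\sqrt n .
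\]
For $0<y\leq n$, we use $w\leq2+(w-2)_+$ on $(-\infty,-y)$, together with \eqref{basic} and the Cauchy--Schwarz inequality, to get
\[
\int\chi_nw(t)\leq2\int_{-\infty}^{-y}\chi_n+C\sqrt n\,\big(1+m(t,-y)^{1/2}\big).
\]
Thus $y\leq C\sqrt n\,(1+m(t,-y)^{1/2})$. Taking $y=n^{2/3}$,
\begin{equation}\label{ml}
\inf_{0\leq t\leq T}m(t,-n^{2/3})\to\infty\qquad\text{as }T\to\infty .
\end{equation}

Now fix $\delta>0$ and use \eqref{integrated} with $t=T$. For $x<-n^{2/3}$ we have $r(0)-r(T)\leq2-r(T)=o(1)$, by \eqref{ml}. For $x>n^{2/3}$ we have $r(0)-r(T)\leq r(0)-q(\delta)=o(1)$. Therefore
\[
\int\chi_n\,(r(0)-r(T))\,dx\leq o(T).
\]
By \eqref{ml} and \eqref{dprop}, $b(r)w^4+d(r)\to0$ uniformly for $x\leq-n$. By \eqref{mr} and the inequality $w^2\leq2m^{1/2}\|w_x\|_{L^2}$, the same function tends to $d(q(\delta))$ uniformly for $x\geq n$. The term $hww_x$ again contributes $O(n^{-1/2})$. So $\int\chi_n'J_\delta\to|d(q(\delta))|$ uniformly on $[0,T]$, and we obtain
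\begin{equation}\label{avg}
\limsup_{T\to\infty}\frac1T\int_0^T\!\!\int_{-n}^nD_\delta\,dx\,dt\leq|d(q(\delta))| .
\end{equation}

Define
\[
\lambda(t)=\inf_{a\in\R}\sum_{R=1}^\infty2^{-R}\min\Big(1,\|w(t,\cdot+a)-k\|_{H^1(-R,R)\cap L^2(-R,\infty)}\Big),
\]
and let $\varepsilon>0$. By Lemma 5.1 there is $\theta>0$ such that $\lambda(t)\leq\varepsilon$ whenever
\[
\delta\leq\theta,\qquad m(t,-n)\geq1/\theta,\qquad m(t,n)\leq\theta,\qquad\int_{-n}^nD_\delta(t)\,dx\leq\theta .
\]
By \eqref{mr}, \eqref{ml}, \eqref{avg} and Chebyshev's inequality, the set $\{\lambda>\varepsilon\}$ has upper density at most $|d(q(\delta))|/\theta$ for every $\delta\in(0,\theta]$. Letting $\delta\to0$, we see that it has density zero. Since $\varepsilon$ is arbitrary, a diagonal argument gives a set of density one along which $\lambda(t)\to0$. This proves (a).

\medskip
\nd{\bf Part (b).} By \eqref{apriori}, \eqref{mleft} and the monotonicity of $m$ in $x$, we have, uniformly in $t\geq0$,
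\begin{equation}\label{tails}
q(m(t,x))\leq\frac Cx\quad(x>0),\qquad m(t,x)\geq2|x|-C\quad(x<0).
\end{equation}
In particular there is $R_0$ such that $|w(t,x)|\leq\eta$ for $x\geq R_0$. Lemma 3.2 with $X\equiv R_0$ gives, for $y\geq0$,
\begin{align}
\limsup_{t\to\infty}\int_{R_0+y}^\infty e(t)\,dx&\leq C\exp(-y),\label{etail}\\
\sup_{t\geq0}m(t,R_0+y)&\leq Cm(0,y/2)+C\exp(-y/2).\label{mtail}
\end{align}
By \eqref{apriori} there are $t_n\to\infty$ with $\int D_0(t_n)\,dx\to0$. Let $a_n$ be given by Lemma 5.1. Since $m(t_n,a_n)\to m_*$, the sequence $a_n$ is bounded, by \eqref{tails}. By \eqref{etail} the convergence in Lemma 5.1 holds in $H^1(-R,\infty)$. The second hypothesis of Lemma 7.2 follows from \eqref{apriori}. Hence \eqref{conv} holds.

It remains to show that $X(t)$ has a limit. By \eqref{conv}, $q(m(t,x+X(t)))\to k(x)$ for every $x$. In particular $X(t)$ is bounded for large $t$, by \eqref{tails}. As in \eqref{AX},
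\[
A(t)-2X(t)=\int_0^\infty q(m(t,x+X(t)))\,dx-\int_{-\infty}^0\big(2-q(m(t,x+X(t)))\big)\,dx .
\]
The first integrand has an integrable majorant by \eqref{mtail} and \eqref{H}. The second has one by \eqref{tails} and Lemma 1.1. By dominated convergence,
\[
A(t)-2X(t)\to\int_0^\infty k\,dx-\int_{-\infty}^0(2-k)\,dx=0 .
\]
By Theorem 4.1, $A(t)$ converges. Thus (b) holds with $a=\frac12\lim_{t\to\infty}A(t)$.

\medskip
\nd{\bf Part (c).} The data satisfying \eqref{H} include $k+C_0^\infty(\R)$, so they are dense. It is therefore enough to prove \eqref{conv} for all $w_0$ in a neighborhood of each such datum $\bar w_0$.

Let $\bar w$ be the corresponding solution, and let $a$ be given by (b). By Theorem 4.1 we can choose $M$ larger than $E(\bar w_0)$ and than $\sup_{t\geq0}\int_{-\infty}^a(\bar w-2)^2$. Take $\omega=\eta/2$ and the corresponding $L$ in Theorem 6.1. By (b), $\bar w(t_0,\cdot+a)$ satisfies \eqref{hyp} for some $t_0$. By Lemma 3.1, so does $w(t_0,\cdot+a)$ for all $w_0$ near $\bar w_0$. After translating in $t$ and $x$ we may suppose that $t_0=0$ and $a=0$. This affects \eqref{conv} only through the value of $\sigma$.

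Let $X_1$ be the function provided by Theorem 6.1, and choose $R_0$ with $k(R_0)\leq\eta/2$. By \eqref{p1} and \eqref{p3},
\begin{equation}\label{last}
|w(t,x)|\leq\eta\quad\text{for }x\geq X_1(t)+R_0,\qquad\sup_{t\geq0}\int_{-\infty}^{X_1(t)}(w-2)^2\,dx<\infty .
\end{equation}
By \eqref{p2}, Lemma 3.2 applies with $X_1+R_0$ in place of $X$. It gives
\[
\limsup_{t\to\infty}\int_{X_1(t)+R_0+y}^\infty e(t)\,dx\leq C\exp(-y).
\]
Take $t_n\to\infty$ in the set $\mathcal T$ of part (a), and let $a_n=a(t_n)$. Since $w(t_n,a_n)\to1$, we have $a_n\leq X_1(t_n)+R_0$ for large $n$. Since $m(t_n,a_n)\to m_*$, \eqref{mleft} and \eqref{last} give $a_n\geq X_1(t_n)-C$. So $a_n-X_1(t_n)$ is bounded, and both hypotheses of Lemma 7.2 hold. This proves \eqref{conv}. \eop

\nd{\bf Corollary 7.3.} {\it Let $w$ be a solution of \eqref{eq} in $k+H^1(\R)$. Suppose that for some function $X$ the set $\{w(t,\cdot+X(t))-k:\ t\geq0\}$ is precompact in $H^1(\R)$. Then $w$ is a translate of $k$.}

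\medskip
\nd{\it Proof.} Take $t_n\to\infty$ in the set $\mathcal T$ of Theorem 7.1(a) such that $w(t_n,\cdot+X(t_n))$ converges in $k+H^1(\R)$. Since $w(t_n,a(t_n))\to1$, the sequence $a(t_n)-X(t_n)$ is bounded. So the limit is a translate of $k$, and conservation of energy gives $E(w_0)=E_*$. Letting $y\to-\infty$ in \eqref{bog}, we find that $w_0'=-g(w_0)$. Hence $w_0$ is a translate of $k$. \eop

\begin{thebibliography}{99}

\bibitem{BL} R. D. Benguria and M. Loss, Connection between the Lieb--Thirring conjecture for Schr\"odinger operators and an isoperimetric problem for ovals on the plane, {\it Contemp. Math.} {\bf 362} (2004), 53--61.

\bibitem{Bo} E. B. Bogomol'nyi, The stability of classical solutions, {\it Soviet J. Nuclear Phys.} {\bf 24} (1976), 449--454.

\bibitem{BK} T. Buckmaster and H. Koch, The Korteweg--de Vries equation at $H^{-1}$ regularity, {\it Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} {\bf 32} (2015), 1071--1098.

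\bibitem{Do} B. Dodson, Global well-posedness and scattering for the defocusing, mass-critical generalized KdV equation, {\it Ann. PDE} {\bf 3} (2017); arXiv:1304.8025.

\bibitem{EHS} G. A. El, M. A. Hoefer and M. Shearer, Dispersive and diffusive-dispersive shock waves for nonconvex conservation laws, {\it SIAM Rev.} {\bf 59} (2017), 3--61.

\bibitem{FLPV} L. G. Farah, F. Linares, A. Pastor and N. Visciglia, Large data scattering for the defocusing supercritical generalized KdV equation, {\it Comm. Partial Differential Equations} {\bf 43} (2018), 118--157.

\bibitem{HM} K. R. Helfrich and W. K. Melville, Long nonlinear internal waves, {\it Annu. Rev. Fluid Mech.} {\bf 38} (2006), 395--425.

\bibitem{Ka} T. Kato, On the Cauchy problem for the (generalized) Korteweg--de Vries equation, {\it Studies in Applied Mathematics}, Adv. Math. Suppl. Stud. {\bf 8} (1983), 93--128.

\bibitem{KPV} C. E. Kenig, G. Ponce and L. Vega, Well-posedness and scattering results for the generalized Korteweg--de Vries equation via the contraction principle, {\it Comm. Pure Appl. Math.} {\bf 46} (1993), 527--620.

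\bibitem{MM} Y. Martel and F. Merle, Asymptotic stability of solitons for subcritical generalized KdV equations, {\it Arch. Ration. Mech. Anal.} {\bf 157} (2001), 219--254.

\bibitem{MV} F. Merle and L. Vega, $L^2$ stability of solitons for KdV equation, {\it Int. Math. Res. Not.} (2003), 735--753.

\bibitem{Mu} C. Mu\~noz, The Gardner equation and the stability of multi-kink solutions of the mKdV equation, {\it Discrete Contin. Dyn. Syst.} {\bf 36} (2016), 3811--3843.

\bibitem{Pa} J. M. Palacios, Local well-posedness for the gKdV equation on the background of a bounded function, {\it Rev. Mat. Iberoam.} {\bf 39} (2023), 341--396.

\bibitem{PW} R. L. Pego and M. I. Weinstein, Asymptotic stability of solitary waves, {\it Comm. Math. Phys.} {\bf 164} (1994), 305--349.

\bibitem{Ta} T. Tao, Two remarks on the generalised Korteweg--de Vries equation, {\it Discrete Contin. Dyn. Syst.} {\bf 18} (2007), 1--14.

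\bibitem{Zh} P. E. Zhidkov, {\it Korteweg--de Vries and Nonlinear Schr\"odinger Equations: Qualitative Theory}, Lecture Notes in Math. {\bf 1756}, Springer, 2001.

\bibitem{A1} {\it Dynamics at and below the ground-state mass for the focusing mass-critical gKdV equation}, preprint, arXiv:2612.38846.

\bibitem{A2} {\it Scattering and soliton resolution for the $L^2$-critical gKdV equation below and near the ground-state mass}, preprint, arXiv:2612.48745.

\end{thebibliography}

\end{document}
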